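\documentclass[a4paper,12pt]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\HH{{\mathbb H}}
\def\E{{\mathcal E}}
\def\A{{\mathcal A}}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\area}{area}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{rmk}[theorem]{Remark}

\title{Gromov widths of disk cotangent bundles without rotational symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that the Gromov width of the disk cotangent bundle of a $1/4$-pinched two-sphere is the length of its longest simple closed geodesic, and that the constant $1/4$ is optimal. We also determine the Gromov width for every ellipsoid in $\R^3$. For $\R P^2$, we prove that the round disk cotangent bundle embeds symplectically into that of any reversible Finsler metric with larger systole. This refines Pu's inequality and answers a question of Chaidez--Tanny on convex bodies in $\R^4$. The embeddings are obtained from generating functions which solve a viscous Hamilton--Jacobi equation.
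\end{abstract}

\section{Introduction}
A metric on a surface determines a symplectic four-manifold, its disk cotangent bundle, and one would like to read off the size of the largest symplectic ball in it from the closed geodesics. Ferreira and Ramos \cite[Theorem 1.1]{FR} proved that the Gromov width is $2\pi$ for the round metrics on $S^2$ and $\R P^2$. Together with Vicente \cite{FRV}, they then computed it for Zoll spheres and for ellipsoids of revolution. Their embeddings come from action-angle coordinates for rotationally symmetric metrics.

For less symmetric spheres, some larger capacities are known. Ferreira \cite{F1} showed that the first ECH capacity of a strictly $1/4$-pinched sphere is twice the length of the shortest closed geodesic, and Bimmermann and Sohn \cite{BS} computed the Hofer--Zehnder capacity $c_{HZ}$ for all ellipsoids. These results bound the Gromov width from above. In this article we construct sharp embeddings without assuming any rotational symmetry.

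All Finsler metrics below are smooth, strongly convex and reversible. Given a Riemannian or Finsler metric $F$ on a surface $M$, we denote by $d_F$ its distance, by $F^*$ its dual norm, and we let
\[D^*_FM=\{(x,p)\in T^*M\mid F^*(x,p)\le1\},\]
with the symplectic form $d\lambda_{can}$. The round metric of curvature $1$ is denoted by $g_0$. We write $X_1\hookrightarrow X_2$ if $X_1$ embeds symplectically into $X_2$. The Gromov width $c_{Gr}(X)$ is the supremum of the numbers $a$ for which $B(a)=\{z\in\R^4\mid\pi|z|^2\le a\}\hookrightarrow X$. For a metric $g$ on $S^2$, let $K$ be its curvature and let $\ell_{max}(g)$ be the supremum of the lengths of its simple closed geodesics. For a metric $F$ on $\R P^2$, let $\sys(F)$ be the length of a shortest noncontractible loop, so that $\sys(g_0)=\pi$. Our main result is the following.

\begin{theorem}\label{thm:main}
\begin{enumerate}[label=(\alph*)]
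\item If $g$ is a Riemannian metric on $S^2$ with $1/4\le K\le1$, then
\[c_{Gr}(D^*_gS^2)=\ell_{max}(g).\]
\item Let $\E\subset\R^3$ be the ellipsoid $x^2/a^2+y^2/b^2+z^2/c^2=1$, where $0<a\le b\le c$. Let $\ell$ be the length of the ellipse $\E\cap\{z=0\}$ and let $d$ be the distance in $\E$ from $(0,b,0)$ to $(0,0,c)$. Then
\[c_{Gr}(D^*\E)=\min\{2\ell,4d\}.\]
\item For every Finsler metric $F$ on $\R P^2$,
\[c_{Gr}(D^*_F\R P^2)\ge2\sys(F).\]
Moreover, if $\sys(F)>\pi$, there is a symplectic embedding $D^*_{g_0}\R P^2\to D^*_F\R P^2$ which maps the zero section onto itself.
\end{enumerate}
\end{theorem}

\begin{rmk}
Comparing volumes in (c) gives the inequality $2\sys^2\le\pi\area$ of Pu \cite{Pu} and its Finsler version due to Ivanov \cite{Iv}. The embedding in (c) lifts to the double covers. So all four embeddings of \cite[Theorem 1.1]{FR} still exist when $g_0$ is replaced by any metric with $\sys(F)>\pi$ and by its lift to $S^2$.

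We do not compute the width for a general metric on $\R P^2$. However, the embedding in (c) is optimal for each Riemannian metric $g$, in that it cannot exist if $\sys(g)<\pi$. Indeed, we could then push forward a function of $\Vert p\Vert_{g_0}$ of slope less than $\pi$ which is at most $-\sys(g)$ on the zero section and has compact support in $\inte D^*_{g_0}\R P^2$. It has no nonconstant $1$-periodic orbits, whereas by Weber \cite{We} every compactly supported Hamiltonian on $\inte D^*_g\R P^2$ with this bound on the zero section has a noncontractible one.
\end{rmk}

When $a<b<c$, the number $4d$ is the length of a closed geodesic of Morse index $3$. It is natural to ask whether formulas such as (a) and (b) hold for all positively curved spheres. They do not.

\begin{theorem}\label{thm:sharp}
\begin{enumerate}[label=(\alph*)]
\item For every $0<\delta<1/4$ there is a metric $g$ on $S^2$ with $\delta\le K\le1$ and $c_{Gr}(D^*_gS^2)<\ell_{max}(g)$.
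\item There is a metric $g$ on $S^2$ with $K>0$ such that $c_{Gr}(D^*_gS^2)$ is smaller than twice the length of any closed geodesic, and smaller than the length of any closed geodesic whose index plus nullity is at least $3$.
\end{enumerate}
\end{theorem}

Theorem \ref{thm:main}(c) also has a consequence in $\R^4$, which we identify with the quaternions $\HH$ so that the symplectic form is $\omega_0(v,w)=\langle vi,w\rangle$. Chaidez and Tanny \cite{CT} deduced from Ivanov's inequality that convex bodies invariant under the quaternion group satisfy Viterbo's inequality, and asked whether the following stronger statement holds.

\begin{cor}\label{cor:Q}
If $X\subset\HH$ is a convex body with $Xi=Xj=X$, then $c_{Gr}(X)=c_{HZ}(X)$.
\end{cor}

To prove Theorem \ref{thm:main} we need both embeddings and obstructions. All of our embeddings come from the next result, in which $\Sigma\subset S^2$ is an open hemisphere.

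\begin{theorem}\label{thm:hemisphere}
Let $F$ be a Finsler metric on $\overline\Sigma$. Suppose that $d_F\ge d_{g_0}$ on $\partial\Sigma\times\partial\Sigma$ and that $F(v)\ge\Vert v\Vert_{g_0}$ for all vectors $v$ based at $\partial\Sigma$. Then for every $0<r<1$ there is a symplectic embedding $rD^*_{g_0}\Sigma\to D^*_F\Sigma$ which is the identity over a neighborhood of $\partial\Sigma$ and maps the zero section onto itself.
\end{theorem}

The proof is related to that of Ivanov \cite{Iv}, who estimates the area of a disk using the cyclic order of the differentials of distance functions. We replace distance functions by solutions of an elliptic equation. The classical argument of Rad\'o and Kneser for harmonic maps, see \cite{Al}, then shows that these form a generating function. Combining Theorem \ref{thm:hemisphere} with a way of unfolding a collar, we obtain the lower bounds for spheres.

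\begin{theorem}\label{thm:lower}
\begin{enumerate}[label=(\alph*)]
\item If $g$ is a metric on $S^2$ with $0<K\le1$, then $c_{Gr}(D^*_gS^2)\ge\min\{\ell_{max}(g),4\pi\}$.
\item If $a<b<c$, then $c_{Gr}(D^*\E)\ge\min\{2\ell,4d\}$.
\end{enumerate}
\end{theorem}

The obstructions are deduced from Hutchings's elementary capacities \cite{Hu} in the first case and from the main theorem of the preprint \cite{BS} in the second.

\begin{prop}\label{prop:upper}
\begin{enumerate}[label=(\alph*)]
\item If $g$ is a metric on $S^2$ with $1/4\le K\le1$, then $c_{Gr}(D^*_gS^2)\le\ell_{max}(g)\le4\pi$.
\item If $a<b<c$, then $c_{Gr}(D^*\E)\le\min\{2\ell,4d\}$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Theorem \ref{thm:lower} and Proposition \ref{prop:upper} give (a), and also (b) when $a<b<c$. The width is monotone and homogeneous in the metric, hence $C^0$-continuous, so (b) holds in general.

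For (c), it suffices to construct the embedding, since the inequality then follows by scaling from $c_{Gr}(D^*_{g_0}\R P^2)=2\pi$. Let $s=\sys(F)>\pi$, let $F_1=(\pi/s)F$ and fix $1<\kappa<s/\pi$. A shortest noncontractible loop $\gamma$ is a simple closed geodesic, which we parametrize by $F_1$-arclength. Let $\theta$ be the covector with $\theta(\dot\gamma)=F_1^*(\theta)=1$ and let $\pm n$ be the unit vectors in $\ker\theta$. Then $F_1(t_1\dot\gamma+t_2n)\ge\max\{|t_1|,|t_2|/2\}$. After applying a diffeomorphism of $\R P^2$, we can assume that $\gamma$ is the projective line covered by $\partial\Sigma$, with unit $g_0$-speed, and that $n$ is $g_0$-orthogonal to $\gamma$ and as $g_0$-short as we wish. So we can assume that $\kappa F_1\ge\Vert\cdot\Vert_{g_0}$ along $\gamma$.

Pull $F_1$ back to $\overline\Sigma$ and let $x,y\in\partial\Sigma$. A path from $x$ to $y$, followed by a boundary arc of length $\pi-d_{g_0}(x,y)$ from $y$ to $-x$, projects to a noncontractible loop. Hence $d_{F_1}(x,y)\ge d_{g_0}(x,y)$. We apply Theorem \ref{thm:hemisphere} to $\kappa F_1$ with $r=\kappa\pi/s$ and extend by the identity over $\gamma$. This embeds $rD^*_{g_0}\R P^2$ into $D^*_{\kappa F_1}\R P^2=rD^*_F\R P^2$. Conjugating by the fiberwise scaling by $r$ finishes the proof.
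\end{proof}

\noindent{\bf Structure of the paper:} Section 2 contains the proof of Theorem \ref{thm:hemisphere} and the unfolding construction. Section 3 treats pinched spheres and proves part (a) of Theorem \ref{thm:lower}, Proposition \ref{prop:upper} and Theorem \ref{thm:sharp}. Part (b) of these three statements is proved in Section 4, and Corollary \ref{cor:Q} in Section 5.

\section{Generating functions and symplectic embeddings}

\subsection{The round hemisphere}
We identify $\Sigma$ with the open unit disk in $\R^2=\C$ by vertical projection. The round norm of a covector $p$ at $x$ is then given by $\Vert p\Vert^2=|p|^2-\langle x,p\rangle^2$. For $|x|,|w|<1$, let
\[S_0(x,w)=\arcsin\langle x,w\rangle.\]
The covector $p=d_xS_0$ satisfies
\begin{equation}\label{eq:round}
p=\frac{w}{\sqrt{1-\langle x,w\rangle^2}},\qquad w=\frac{p}{\sqrt{1+\langle x,p\rangle^2}},\qquad1-\Vert p\Vert^2=\frac{1-|w|^2}{1-\langle x,w\rangle^2}.
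\end{equation}
So $\Vert d_xS_0\Vert\le|w|$, and $w\mapsto d_xS_0$ is a diffeomorphism onto $\{\Vert p\Vert<1\}$. By symmetry, $x\mapsto d_wS_0$ is an embedding for each $w$.

By a \emph{variation} of a smooth function $S(x,w)$ we mean a function of $x$ of the form
\[S(x,w)-S(x,w')\ \text{ with }w\ne w',\qquad\text{or}\qquad d_wS(x,w)\xi\ \text{ with }\xi\ne0.\]
We say that $S$ is \emph{twisting} if its variations have no critical points. Equivalently, $w\mapsto d_xS$ is an injective immersion for every $x$. In particular $S_0$ is twisting.

\begin{lemma}\label{lem:two}
The restriction of a variation of $S_0$ to a circle $|x|=\rho$, where $0<\rho<1$, has exactly two critical points.
\end{lemma}
\begin{proof}
On this circle $\langle x,w\rangle^2+\langle ix,w\rangle^2=\rho^2|w|^2$. So
\[d_xS_0(ix)=\frac{t}{\sqrt{1+t^2}},\qquad\text{where }t=\langle ix,z(w)\rangle\text{ and }z(w)=\frac{w}{\sqrt{1-\rho^2|w|^2}}.\]
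The critical points are therefore the points at which $ix$ is orthogonal to $z(w)-z(w')$ or to $dz_w(\xi)$, respectively. These vectors are nonzero because $z$ is an embedding.
\end{proof}

\subsection{A viscous Hamilton--Jacobi equation}
Let $F$ and $r$ be as in Theorem \ref{thm:hemisphere} and let $1<\kappa<1/r$. There is a closed collar $N$ of $\partial\Sigma$ such that $d_{g_0}\le\kappa d_F$ on $N\times N$. Otherwise, there would be pairs violating this inequality and converging to some $x,y\in\partial\Sigma$. This contradicts the first hypothesis if $x\ne y$ and the second one if $x=y$. By fiberwise scaling, it is enough to prove the theorem for $\kappa F$ and $\kappa r$. So from now on we assume that
\begin{equation}\label{eq:collar}
d_{g_0}\le d_F\text{ on }N\times N,\qquad\text{and hence }F^*\le\Vert\cdot\Vert\text{ over }N.
\end{equation}

Fix closed disks $\Omega,\Omega'\subset\Sigma$ centered at $0$ with $\Omega\subset\inte\Omega'$ and $\Sigma\setminus\inte\Omega\subset\inte N$. By \eqref{eq:round}, there is $s_0\in(1/2,1)$ such that every covector over $\Omega'$ with $\Vert p\Vert\le r$ equals $d_xS_0(x,w)$ for some $|w|<s_0$. Let $W=\{|w|\le s_0\}$ and fix $s_0<s_1<s_2<1$.

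\begin{prop}\label{prop:HJ}
There is a smooth twisting function $S:\Omega\times W\to\R$ such that $S=S_0$ on $\partial\Omega\times W$ and $F^*(d_xS)<1$ everywhere.
\end{prop}
\begin{proof}
Let $H=h\circ F^*$, where $h$ is smooth, nondecreasing, constant near $0$, and $h(t)=t$ for $t\ge1/2$. For small $\epsilon>0$ we define $S(\cdot,w)$ to be the solution of
\begin{equation}\label{eq:HJ}
\epsilon\Delta S=H(x,\nabla S)-s_2\ \text{ in }\Omega,\qquad S=S_0(\cdot,w)\ \text{ on }\partial\Omega.
\end{equation}
Here $\nabla$ and $\Delta$ are the Euclidean operators in $x$.

\medskip\noindent\textbf{Step 1: Existence.} Multiply the right hand side of the equation by $t\in[0,1]$. Since $H_p$ is bounded, a solution satisfies a linear equation $\epsilon\Delta S-\langle X,\nabla S\rangle=t(H(x,0)-s_2)$ with $X$ uniformly bounded. The maximum principle, the $W^{2,q}$ estimates and the Schauder estimates \cite[Theorems 3.7, 9.13 and 6.6]{GT} then bound $S$ in $C^{2,\alpha}$, independently of $t$. The linearized operator has no term of order zero, so its Dirichlet problem is uniquely solvable. The continuity method gives a solution of \eqref{eq:HJ}. It is unique by the maximum principle, and it is smooth in $(x,w)$ by elliptic regularity and the implicit function theorem.

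\medskip\noindent\textbf{Step 2: $S$ is twisting.} Subtracting two copies of \eqref{eq:HJ}, or differentiating in $w$, we see that a variation $v$ of $S$ solves $\Delta v=\langle X,\nabla v\rangle$ for some smooth $X$. By Lemma \ref{lem:two}, the only critical points of $v|_{\partial\Omega}$ are its maximum and its minimum. At these points $\nabla v\ne0$ by Hopf's lemma.

Suppose that $x_0$ is an interior critical point. By \cite{HW}, the leading term of $v-v(x_0)$ at $x_0$ is a nonzero homogeneous harmonic polynomial, of degree at least $2$. So there are four short segments issuing from $x_0$ on which $v-v(x_0)$ is alternately positive and negative. By the maximum principle, each component of $\{v>v(x_0)\}$ meets $\partial\Omega$. This set intersects $\partial\Omega$ in an arc, so it is connected, and the same holds for $\{v<v(x_0)\}$. We can thus close up the four segments to two loops which meet only at $x_0$ and cross there. This is impossible in the plane.

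\medskip\noindent\textbf{Step 3: A lower barrier.} From now on, constants are independent of $\epsilon$ and $w$. By \eqref{eq:collar}, the function
\[x\mapsto\min_{y\in N}\left(S_0(y,w)+s_0\,d_F(x,y)\right)\]
agrees with $S_0(\cdot,w)$ on $N$, and it is $s_0$-Lipschitz for $d_F$. We mollify it and patch the result with $S_0$ near $\partial\Omega$ using a fixed cutoff function. This gives smooth functions $\Phi=\Phi(\cdot,w)$ on $\Omega$ with
\[\Phi=S_0\text{ on }\partial\Omega,\qquad F^*(\nabla\Phi)\le s_1,\qquad|\Delta\Phi|\le C.\]
At an interior minimum of $S-\Phi$ we would have $-\epsilon C\le\epsilon\Delta S\le s_1-s_2$, which is false for small $\epsilon$. So $S\ge\Phi$. In particular $S_\nu\ge\Phi_\nu$ on $\partial\Omega$, where $\nu$ is the inner unit normal.

\medskip\noindent\textbf{Step 4: The gradient bound.} We use Bernstein's method. Let $m$ be the maximum of $H(x,\nabla S)=s_2+\epsilon\Delta S$ on $\Omega$, attained at $x_0$, and suppose that $m\ge1$. Near $(x_0,\nabla S(x_0))$ we have $H=F^*$, and $|\nabla S(x_0)|$ is comparable to $m$. We claim that
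\begin{equation}\label{eq:claim}
\Delta S(x_0)\le Cm.
\end{equation}
This gives $m\le s_2+C\epsilon m$, which contradicts $m\ge1$ for small $\epsilon$ and proves the proposition.

If $x_0$ is interior, then $\nabla\Delta S(x_0)=0$. The function $G=(F^*)^2$ is $2$-homogeneous and uniformly convex in $p$, and $G(x,\nabla S)$ has a local maximum at $x_0$. Taking its Laplacian there, and summing over repeated indices, we obtain
\[0\ge G_{p_ip_j}S_{ik}S_{jk}+2G_{p_ix_k}S_{ik}+G_{x_kx_k}\ge C^{-1}|\nabla^2S|^2-Cm|\nabla^2S|-Cm^2.\]
Hence $|\nabla^2S|=O(m)$, and \eqref{eq:claim} follows.

If $x_0\in\partial\Omega$, let $\tau$ be a unit tangent vector and let $Y=H_p(x_0,\nabla S)$. Then $F(Y)=1$, $\langle Y,\nabla S\rangle=m$ and $\langle Y,\nabla\Phi\rangle\le s_1$. Since $S_\tau=\Phi_\tau$,
\[Y_\nu(S_\nu-\Phi_\nu)\ge m-s_1\ge(1-s_1)m.\]
By Step 3, $0\le S_\nu-\Phi_\nu\le Cm$. So $Y_\nu$ is bounded below by a positive constant. Differentiating the boundary condition twice gives $S_{\tau\tau}=O(m)$ for the tangential entry of the Hessian. At $x_0$, the tangential derivative of $H(x,\nabla S)$ vanishes and its inner normal derivative is nonpositive. As $H_x=O(m)$, this means that
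\[Y_\tau S_{\tau\tau}+Y_\nu S_{\tau\nu}=O(m),\qquad Y_\tau S_{\tau\nu}+Y_\nu S_{\nu\nu}\le Cm.\]
The first relation gives $S_{\tau\nu}=O(m)$. The second then bounds $S_{\nu\nu}$ above by a multiple of $m$, which proves \eqref{eq:claim}.
\end{proof}

\subsection{The embedding}
\begin{proof}[Proof of Theorem \ref{thm:hemisphere}]
We first glue $S$ to $S_0$. We claim that for $x\in\partial\Omega$ and $t\in[0,1]$, the map
\begin{equation}\label{eq:convex}
w\mapsto(1-t)\,d_xS+t\,d_xS_0
\end{equation}
is an embedding of $W$. If not, there are corresponding variations $v$ of $S$ and $v_0$ of $S_0$ with $(1-t)dv+t\,dv_0=0$ at $x$. Then $x$ is a critical point of $v|_{\partial\Omega}=v_0|_{\partial\Omega}$, say its maximum. Neither $v$ nor $v_0$ has critical points in $\Omega$. So both attain their maximum over $\Omega$ at $x$, with negative inner normal derivative, which is a contradiction.

Consider the maps \eqref{eq:convex}, the maps $d_xS$ for $x\in\Omega$, and the maps $d_xS_0$ for $x\in\Omega'\setminus\inte\Omega$. They form a compact family of embeddings in $C^1(W,\R^2)$. They take values in $\{F^*<1\}$, by Proposition \ref{prop:HJ}, \eqref{eq:collar} and convexity. Extend $S$ by $S_0$ outside $\Omega$ and let
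\[\widehat S=S+\zeta\cdot(S*\eta_\delta-S).\]
Here $\eta_\delta$ is a nonnegative mollifier of radius $\delta$ in the variable $x$, and $\zeta(x)$ is a cutoff function supported in $\inte\Omega'$ and equal to $1$ near $\Omega$. As a map from $\Sigma$ to $C^1(W)$, the extension $S$ is continuous, and it is smooth up to $\partial\Omega$ from both sides. So for $x\in\Omega'$, the map $d_x\widehat S$ is $O(\delta)$-close in $C^1(W,\R^2)$ to a member of our family based within distance $\delta$ of $x$. Embeddings form a $C^1$-open set. Hence, for small $\delta$, the smooth function $\widehat S$ is twisting and satisfies $F^*(d_x\widehat S)<1$.

On $\Omega'\times W$ we define
\[\alpha(x,w)=(x,d_x\widehat S),\qquad\beta(x,w)=(w,d_w\widehat S),\]
and we define $\alpha_0,\beta_0$ in the same way using $S_0$. The maps $\alpha$, $\alpha_0$ and $\beta_0$ are embeddings. The mixed Hessian of $\widehat S$ is invertible, so for each $w$ the map $x\mapsto d_w\widehat S$ is a local diffeomorphism of $\Omega'$. Near $\partial\Omega'$ it agrees with the embedding $x\mapsto d_wS_0$. Counting preimages by the degree, we see that it is an embedding with the same image. So we can define
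\[\Psi=\alpha\circ\beta^{-1}\circ\beta_0\circ\alpha_0^{-1}:rD^*_{g_0}\Omega'\to D^*_F\Omega'.\]
Since $\alpha^*\lambda_{can}+\beta^*\lambda_{can}=d\widehat S$ and $\alpha_0^*\lambda_{can}+\beta_0^*\lambda_{can}=dS_0$, this embedding is symplectic. It is the identity over a neighborhood of $\partial\Omega'$, and by \eqref{eq:collar} it extends by the identity to an embedding $rD^*_{g_0}\Sigma\to D^*_F\Sigma$.

The zero section corresponds to $w=0$. So it is mapped onto the graph of $df$, where $f=\widehat S(\cdot,0)$ is supported in $\inte\Omega'$. The graphs of $t\,df$, $t\in[0,1]$, lie in $\{F^*<1\}$. Cutting off the Hamiltonian $f$ away from these graphs, we obtain a Hamiltonian diffeomorphism supported in $\inte D^*_F\Omega'$ which takes the graph of $df$ to the zero section. Its composition with $\Psi$ is the required embedding.
\end{proof}

\subsection{Fillings of a circle and unfolding}
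For spheres we use Theorem \ref{thm:hemisphere} in the following form.

\begin{prop}\label{prop:filling}
Let $(D,g)$ be a compact Riemannian disk. Suppose that there is a weakly monotone map $\sigma:\partial D\to\R/L\Z$ of degree one which is $1$-Lipschitz for the distance $d_g$ of $D$. Then $c_{Gr}(D^*_g\inte D)\ge L$.
\end{prop}
\begin{proof}
We can assume that $L=2\pi$. Let $\kappa>1$. Mollifying $\sigma$ in the arclength parameter and averaging with a linear map of small weight, we obtain a diffeomorphism $\sigma'$ which is uniformly close to $\sigma$ and has derivative at most $\sqrt\kappa$. We can take $\sigma'$ to be $\kappa$-Lipschitz for $d_g$. Indeed, for nearby points the distance along $\partial D$ is at most $\sqrt\kappa\,d_g$, and for the other pairs uniform closeness suffices. Extend $\sigma'$ to a diffeomorphism $D\to\overline\Sigma$ which takes unit normals to unit normals. The push-forward of $\kappa^2g$ satisfies the hypotheses of Theorem \ref{thm:hemisphere}. By \cite[Theorem 1.4]{FR}, $\inte D^*_{g_0}\Sigma$ is symplectomorphic to $\inte B(2\pi)$. So $c_{Gr}(D^*_g\inte D)\ge2\pi r/\kappa$ for all $r<1<\kappa$.
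\end{proof}

The next lemma lets us trade one half of a symmetric collar for a stretching of the other half by a factor of up to $2$.

\begin{lemma}\label{lem:unfold}
Let $(M,g)$ be a surface and let $N\subset M$ be an open annulus with coordinates $(u,v)\in(-R,R)\times\R/T\Z$ in which
\[g=(U(u)+V(v))(du^2+dv^2),\]
where $U$ is even and $U'>0$ on $(-R,0)$. Let $D\subset M$ be a closed disk bounded by $\{u=0\}$ with $D\cap N=\{u\le0\}$. Let $\chi:(-R,0]\to[1,2]$ be smooth and equal to $1$ on some interval $(-R,-R']$. Define $g_\chi$ on $D$ to be $(U+V)(\chi(u)^2du^2+dv^2)$ on $D\cap N$ and $g$ elsewhere. Then $D^*_{g_\chi}\inte D\hookrightarrow D^*_gM$.
\end{lemma}
\begin{proof}
Let $h=p^2-U(u)$ on $(-R,R)\times\R$ and $h_\chi=p^2/\chi^2-U(u)$ on $(-R,0)\times\R$. Over $N$, the two disk bundles are given by $h(u,p_u)\le V-p_v^2$ and $h_\chi(u,p_u)\le V-p_v^2$. So it is enough to find an area preserving embedding $\psi:(-R,0)\times\R\to(-R,R)\times\R$ such that $h\circ\psi=h_\chi$ and $\psi$ is the identity for $u<-R'$. We then take $\psi\times\mathrm{id}$ over $N$ and the identity over $D\setminus N$.

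Let $\varphi^t$ and $\varphi_\chi^t$ be the Hamiltonian flows of $h$ and $h_\chi$, and let $Z=\{u<-R'\}\cup\{p=0,\ u<0\}$. Each trajectory of $h_\chi$ meets $Z$ either in one point or in an arc on which the two flows agree. We set
\[\psi(\varphi_\chi^t(z))=\varphi^t(z),\qquad z\in Z.\]
If $z=(u_0,p_0)\in Z$ has energy $E$, the time that $\varphi_\chi$ takes to go from $u_0$ to $0$ is
\[\int_{u_0}^0\frac{\chi\,du}{2\sqrt{U+E}}\le\int_{u_0}^{-u_0}\frac{du}{2\sqrt{U+E}}.\]
The right hand side is the time that $\varphi$ takes to go from $u_0$ to $-u_0$, and $p$ does not vanish in between. So $\psi$ is well defined and maps each arc $\{h_\chi=E,\pm p>0\}$ injectively into $\{h=E,\pm p>0\}$. As it fixes $\{p=0\}$, it is injective. Finally, each trajectory crosses a curve in $Z$ which is transverse to both flows, and on which $h=h_\chi$. In the two systems of energy-time coordinates based on this curve, $\psi$ is the identity. Hence it is smooth and area preserving.
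\end{proof}

\section{Disk cotangent bundles of pinched spheres}

\subsection{The lower bound}
\begin{proof}[Proof of Theorem \ref{thm:lower}(a)]
Let $\gamma$ be a simple closed geodesic of length $L$. The normal exponential map of $\gamma$ pulls $g$ back to $dr^2+G(r,s)^2ds^2$, where $s\in\R/L\Z$, $G_{rr}=-KG$, $G(0,s)=1$ and $G_r(0,s)=0$. Since $0<K\le1$, Sturm comparison gives $G\ge\cos r$ and $rG_r<0$ for $0<|r|<\pi/2$.

We recall why this map is injective on $\{|r|<\pi/2\}$. Suppose that the largest $r_*$ for which it is injective on $\{|r|<r_*\}$ is less than $\pi/2$. Then two distinct points with $|r|\le r_*$ have the same image $q$. Near $q$ we obtain two branches $\rho_1,\rho_2$ of $|r|$ for which the sets $\{\rho_i<r_*\}$ are disjoint. This forces $\rho_1(q)=\rho_2(q)=r_*$ and $\nabla\rho_1=-\nabla\rho_2$ at $q$. Along the geodesic through $q$ orthogonal to these gradients, each $\rho_i$ has second derivative $-|G_r|/G<0$ at $q$. So the two sets intersect, a contradiction.

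Fix $0<r_0<r_1<\pi/2$. Interpolating between $G$ and $\cos r$, we obtain a metric $g'\le g$ on $S^2$ which equals $dr^2+\cos^2r\,ds^2$ on $N=\{|r|<r_1\}$. Note that $D^*_{g'}S^2\subset D^*_gS^2$. With $du=dr/\cos r$ and $v=s$, the metric $g'$ has the form required in Lemma \ref{lem:unfold}, with $U=\cos^2r$ and $V=0$. We take $\chi=2$ on the collar $\{-r_0\le r\le0\}$, where $g'_\chi=4dr^2+\cos^2r\,ds^2$.

Consider a path in $(D,g'_\chi)$ with endpoints on $\partial D$. If it leaves this collar, its length is at least $4r_0$. Otherwise, it develops onto the sphere of radius $2$, with latitude $r$ and longitude $s/2$. If $s$ changes by $t$ along the path and $|t|\le2\pi$, its length is at least $|t|$. If $|t|>2\pi$, it meets the meridian at longitude $\pi/2$ from its first endpoint before the one at longitude $\pi/2$ from its last endpoint, so its length is at least $2\pi>4r_0$. Therefore
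\[d_{g'_\chi}(x,y)\ge\min\{d_\gamma(x,y),4r_0\},\qquad x,y\in\partial D,\]
where $d_\gamma\le L/2$ is the distance along $\gamma$. Let $L'=\min\{L,8r_0\}$. Then $\sigma=L's/L$ is a $1$-Lipschitz map to $\R/L'\Z$. Proposition \ref{prop:filling} and Lemma \ref{lem:unfold} give $c_{Gr}(D^*_gS^2)\ge L'$. Now let $r_0\to\pi/2$ and take the supremum over $\gamma$.
\end{proof}

\subsection{The upper bound}
Let $c(g)$ be the first of Hutchings's elementary capacities of $D^*_gS^2$. By \cite[Theorem 6]{Hu}, this capacity is monotone and conformal and takes the value $a$ on $B(a)$. When it is finite on a Liouville domain, it is a finite sum of actions of closed Reeb orbits. Moreover $c(g_0)=2\pi$, see \cite[Remark 14 and Theorem 17]{Hu} and \cite[Theorem 1.1]{F2}. Hence $c(g)$ is finite and continuous in $g$, it is a sum of lengths of closed geodesics, and $c_{Gr}(D^*_gS^2)\le c(g)$.

We also need two classical facts about metrics on $S^2$, see \cite[\S 2.6 and \S 3.4]{Kl}. If $0<K\le1$, the injectivity radius is at least $\pi$, so geodesic loops have length at least $2\pi$. If $K\ge1/4$, simple closed geodesics have length at most $4\pi$, by a theorem of Toponogov. The resulting gap in the length spectrum is also used in \cite{F1}.

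\begin{proof}[Proof of Proposition \ref{prop:upper}(a)]
We use the solutions of the Weyl and Minkowski problems \cite{Ni}. By the first, $g$ is the metric of a smooth convex surface in $\R^3$. By the second, a smooth positive function $\rho$ on the unit sphere is the inverse curvature of a smooth convex surface, as a function of the normal $\nu$, if and only if $\int\rho\,\nu=0$. This surface is unique up to translation, and it depends smoothly on $\rho$ because the linearized problem is invertible modulo translations. The functions $\rho_t=2t+(1-t)/K$ thus give a smooth path of metrics $g^t$, $t\in[0,1]$, with $g^0=g$. Their curvature lies in $(1/4,1)$ for $t>0$, and $g^1$ has constant curvature $1/2$.

For $t>0$, simple closed geodesics of $g^t$ have length in $(2\pi,4\pi)$. Any other closed geodesic splits into two loops, and so has length greater than $4\pi$. Therefore $c(g^t)\ne4\pi$. Since $c(g^1)=2\sqrt2\pi<4\pi$, it follows that $c(g^t)<4\pi$ for all $t>0$. So $c(g^t)$ is the length of a single simple closed geodesic.

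As $t\to0$, a subsequence of these geodesics converges in $C^1$ to a closed geodesic of $g$ of length $c(g)$. The limit has no transverse self-intersections. It is not multiply covered, because a simple loop in an annulus winds at most once. Hence $c_{Gr}(D^*_gS^2)\le c(g)\le\ell_{max}(g)\le4\pi$.
\end{proof}

\subsection{The pinching constant}
\begin{proof}[Proof of Theorem \ref{thm:sharp}(a)]
Choose $3<m<8$ with $1/(1+m)>\delta$. Let $\zeta:\R\to[0,1]$ be a compactly supported smooth function equal to $1$ near $0$. Define $\varphi$ by $\varphi(0)=\varphi'(0)=0$ and $\varphi''(t)=-m\zeta(t/\eta)$. Then $\varphi\le0$, and $\varphi$ and $\varphi'$ are $O(\eta)$ on bounded intervals. On the unit sphere in $\R^3$, let
\[g^\beta=e^{2\varphi(z-\beta(x^2-y^2))}g_0.\]
For $\beta=0$ the curvature is $1+m(1-z^2)\zeta(z/\eta)+O(\eta)$. So we can fix $\eta$ such that $\min K>\delta\max K$ for all small $\beta$. Since $g^\beta\le g_0$, \cite[Theorem 1.1]{FR} gives $c_{Gr}(D^*_{g^\beta}S^2)\le2\pi$.

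Up to terms of third order in $(r,r',\beta)$, the curve with latitude $r(\theta)$ has length
\[2\pi+\frac12\int_0^{2\pi}\left(r'^2-r^2-m(r-\beta\cos2\theta)^2\right)d\theta.\]
The linearized geodesic equation is $r''+(1+m)r=m\beta\cos2\theta$, and $\sqrt{1+m}\notin\Z$. By the implicit function theorem, $g^\beta$ has a simple closed geodesic with $r=\frac{m\beta}{m-3}\cos2\theta+O(\beta^2)$. Its length is
\[2\pi+\frac{3\pi m}{2(m-3)}\beta^2+O(\beta^3),\]
which exceeds $2\pi$ for small $\beta\ne0$. It remains to rescale $g^\beta$ so that $\max K=1$.
\end{proof}

\section{Disk cotangent bundles of ellipsoids}

\subsection{Elliptic coordinates and actions}
Assume that $a<b<c$. In Jacobi's elliptic coordinates $\lambda\in[a^2,b^2]$ and $\mu\in[b^2,c^2]$, see \cite[\S 3.5]{Kl}, the metric of $\E$ is
\[(\mu-\lambda)\left(f(\lambda)^2d\lambda^2+f(\mu)^2d\mu^2\right),\qquad f(t)=\frac12\sqrt{\frac{t}{|(t-a^2)(t-b^2)(t-c^2)|}}.\]
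The sets $\{\lambda=a^2\}$ and $\{\mu=c^2\}$ are the ellipses $\{x=0\}$ and $\{z=0\}$. The set $\{\lambda=b^2\}$ consists of two arcs of $\{y=0\}$, each joining two umbilics. Its complement $N$ is an annulus with smooth coordinates $(u,v)$, where
\[u=\operatorname{sign}(x)\int_{a^2}^\lambda f(t)\,dt,\qquad|dv|=f(\mu)|d\mu|.\]
There the metric is $(\mu(v)-\lambda(u))(du^2+dv^2)$, and $\mu(v)$ is invariant under the half turn of the $v$-circle. So Lemma \ref{lem:unfold} applies to $D=\E\cap\{x\le0\}$, with $U=-\lambda$ and $V=\mu$.

For $\tau\in[a^2,c^2]$, we define
\[I(\tau)=4\int_{a^2}^{b^2}\sqrt{(\tau-t)_+}\,f(t)\,dt,\qquad J(\tau)=4\int_{b^2}^{c^2}\sqrt{(t-\tau)_+}\,f(t)\,dt,\]
and $\A=2I+J$. Note that $\A(c^2)=2\ell$. In the time $dt=ds/(\mu-\lambda)$, where $s$ is arclength, a geodesic in $N$ satisfies
\[\dot u^2=\tau-\lambda(u),\qquad\dot v^2=\mu(v)-\tau\]
for a constant $\tau$. If $a^2<\tau<b^2$, then $u$ oscillates with period $2I'(\tau)$ and $v$ rotates with period $-2J'(\tau)$. Let $\varrho=-J'/I'$, so that $\A'=(2-\varrho)I'$.

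\begin{lemma}\label{lem:monotone}
The function $\varrho$ is greater than $1$. It is strictly decreasing on $(a^2,b^2)$ and strictly increasing on $(b^2,c^2)$.
\end{lemma}
\begin{proof}
Let $e_1<e_2<e_3<e_4$ be the numbers $a^2,b^2,c^2,\tau$ in increasing order and let $q(t)=\prod_i|t-e_i|^{-1/2}$. Then $I'=\int_{e_1}^{e_2}\sqrt t\,q\,dt$ and $-J'=\int_{e_3}^{e_4}\sqrt t\,q\,dt$. By Cauchy's theorem, $q$ has the same integral over these two intervals. So $\varrho=M_2/M_1>1$, where $M_1$ and $M_2$ are the means of $\sqrt t$ over $[e_1,e_2]$ and $[e_3,e_4]$ with weight $q$.

The derivative of a weighted mean with respect to a parameter of the weight is the covariance of the integrand with the logarithmic derivative of the weight. On $[e_3,e_4]$, the function $\partial_{e_2}\log q=1/(2(t-e_2))$ decreases with $t$. So $\partial_{e_2}M_2<0$. On $[e_1,e_2]$, substitute $t=e_1+s(e_2-e_1)$. The weight becomes proportional to $(s(1-s)(e_3-t)(e_4-t))^{-1/2}$, whose logarithmic derivative in $e_2$ is
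\[\frac s2\left(\frac1{e_3-t}+\frac1{e_4-t}\right).\]
This increases with $s$, and $\sqrt t$ increases with both $s$ and $e_2$. So $\partial_{e_2}M_1>0$. We have only used that $\sqrt t$ is increasing, so reflecting the $t$-axis gives $\partial_{e_3}M_1<0<\partial_{e_3}M_2$. The lemma follows, since $\tau=e_2$ on $(a^2,b^2)$ and $\tau=e_3$ on $(b^2,c^2)$.
\end{proof}

The relation between $4d$ and geodesics of index $3$ in the next lemma is also noted in \cite{BS}.

\begin{lemma}\label{lem:min}
We have $\min\A=\min\{2\ell,4d\}$. Moreover, $4d$ is the length of a simple closed geodesic of Morse index $3$.
\end{lemma}
\begin{proof}
Take a shortest path from $Q=(0,0,c)$ to $P=(0,b,0)$. Replacing its coordinates by their absolute values, we can assume that it lies in the closed positive octant. Since $\mu(Q)=b^2$, its constant $\tau$ lies in $[a^2,b^2]$. If $\tau=b^2$, it runs along $\{y=0\}$ and misses $P$. So $\tau<b^2$, and $v$ makes a quarter turn. The half turns of $\E$ about the coordinate axes extend the path to a simple closed geodesic $\gamma$ of length $4d$.

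\textbf{Case $\tau>a^2$:} Along the path $u$ makes half an oscillation. So $\varrho(\tau)=2$ and $d=\int(\dot u^2+\dot v^2)\,dt=\A(\tau)/4$. Shifting the phase of $u$ relative to $v$ gives a family of closed geodesics. The corresponding normal Jacobi field $Y$ along $\gamma$ is periodic and vanishes exactly at the four turning points of $u$. By Sturm--Liouville theory, $\gamma$ has index at least $3$. On the other hand, the four arcs between $\pm P$ and $\pm Q$ are minimizing, so the index form is nonnegative on the fields vanishing at these four points. It stays nonnegative on the sum of this space with $\R Y$, which has codimension $3$. So the index is $3$.

\textbf{Case $\tau=a^2$:} Now $\gamma=\{x=0\}$ and again $d=\A(\tau)/4$. Write $\lambda=a^2+k^2u^2+O(u^4)$ and let $T$ be the period of $\gamma$ in the time $t$. The index form is $\int_0^T(\dot u^2-k^2u^2)\,dt$, and $kT/2\pi$ is the limit $\varrho(a^2)$ of $\varrho$ at $a^2$. A quarter of $\gamma$ is minimizing, so $\varrho(a^2)\le2$. By Lemma \ref{lem:monotone}, $\varrho(a^2)>1$. The index is the number of integers $n$ with $|n|<\varrho(a^2)$, which is $3$.

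In both cases, Lemma \ref{lem:monotone} shows that $\A(\tau)=4d$ is the minimum of $\A$ on $[a^2,b^2]$. It also shows that on $(b^2,c^2)$ the sign of $\A'$ can only change from positive to negative. So on this interval $\A\ge\min\{\A(b^2),\A(c^2)\}\ge\min\{4d,2\ell\}$.
\end{proof}

\subsection{The Gromov width}
\begin{proof}[Proof of Proposition \ref{prop:upper}(b)]
The main theorem of \cite{BS} states that $c_{HZ}(D^*\E)$ is the minimum of $2\ell$ and the length of a shortest closed geodesic of Morse index $3$. Since $c_{Gr}\le c_{HZ}$, the claim follows from Lemma \ref{lem:min}.
\end{proof}

The balls that we now construct lie over the complement of an arc between two umbilics. This is the billiard table used in \cite{BS} to bound $c_{HZ}$ from below.

\begin{proof}[Proof of Theorem \ref{thm:lower}(b)]
Let $\chi$ be as in Lemma \ref{lem:unfold}, regarded as a function of $\lambda$. We define
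\[I_\chi(\tau)=2\int_{a^2}^{b^2}\chi(t)\sqrt{(\tau-t)_+}\,f(t)\,dt,\qquad L=\min(2I_\chi+J).\]
As $\chi$ increases to $2$, $I_\chi$ converges uniformly to $I$, and so $L\to\min\A$. By Proposition \ref{prop:filling} and Lemmas \ref{lem:unfold} and \ref{lem:min}, it is enough to find a weakly monotone map $\sigma:\partial D\to\R/L\Z$ of degree one which is $1$-Lipschitz for $d_{g_\chi}$.

Let $m_\tau$ be the measure $\sqrt{(\mu-\tau)_+}\,|dv|$ on $\partial D$. It decreases with $\tau$ and gives mass $J(\tau)/2$ to every half of the $v$-circle. Since $J(c^2)=0<L\le J(a^2)$, there is $\tau_0$ with $J(\tau_0)=L$. We let $\sigma$ be a primitive of $m_{\tau_0}$.

Let $\gamma$ be a smooth path in $D$ from $q_1\in\partial D$ to $q_2\in\partial D$. After a small perturbation, it avoids the umbilics and meets $\{\lambda=b^2\}$ finitely many times. We claim that there are $\tau$ and an arc $\Gamma\subset\partial D$ from $q_1$ to $q_2$ such that
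\begin{equation}\label{eq:length}
\operatorname{length}_{g_\chi}(\gamma)\ge I_\chi(\tau)+m_\tau(\Gamma).
\end{equation}
We take $\tau=\max_\gamma\lambda$ if $\gamma\subset N$, and $\tau=\min_\gamma\mu$ otherwise. Then $\lambda\le\tau\le\mu$ along $\gamma$, and the Cauchy--Schwarz inequality gives
\[\operatorname{length}_{g_\chi}(\gamma)\ge\int_\gamma\chi\sqrt{\tau-\lambda}\,|du|+\int_\gamma\sqrt{\mu-\tau}\,|dv|.\]
The function $\lambda$ goes from $a^2$ to $\min\{\tau,b^2\}$ and back, so the first integral is at least $I_\chi(\tau)$. If $\gamma\subset N$, the second integral is the $m_\tau$-length of the projection of $\gamma$ to $\partial D$, and \eqref{eq:length} follows. Otherwise, we note that the second integral is the total variation along $\gamma$ of the continuous function
\[\theta=\operatorname{sign}(z)\int_\mu^{c^2}\sqrt{(t-\tau)_+}\,f(t)\,dt.\]
At a point of $\gamma$ with $\mu=\tau$, this function equals $\pm J(\tau)/4$, say $J(\tau)/4$. So the variation is at least $\sum_i(J(\tau)/4-\theta(q_i))$. This is the $m_\tau$-length of a path in $\partial D$ from $q_1$ to $(0,0,c)$ and then to $q_2$, which proves \eqref{eq:length}.

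If $\Gamma$ contains half of the $v$-circle, the right hand side of \eqref{eq:length} is at least $I_\chi(\tau)+J(\tau)/2\ge L/2$, the diameter of $\R/L\Z$. If not, $\Gamma$ is contained in such a half. Since the measure $m_{\tau_0}-m_\tau$ has a sign,
\[m_{\tau_0}(\Gamma)\le m_\tau(\Gamma)+\tfrac12(L-J(\tau))_+\le m_\tau(\Gamma)+I_\chi(\tau).\]
In both cases the distance from $\sigma(q_1)$ to $\sigma(q_2)$ is at most the length of $\gamma$.
\end{proof}

\subsection{Other convex spheres}
\begin{proof}[Proof of Theorem \ref{thm:sharp}(b)]
We smooth the Calabi--Croke sphere \cite{Cr}, which is the double of an equilateral triangle of side $1$. It has area $\sqrt3/2$ and three cone points of angle $2\pi/3$. It is the quotient of the plane by the group generated by the rotations by $2\pi/3$ about the points of the unit triangular lattice. Distinct lattice points over the same cone point are at least $\sqrt3$ apart, and nontrivial translations in the group have length at least $\sqrt3$.

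A spherical cap of radius $\arccos(1/3)$ fits tangentially into a cone of angle $2\pi/3$. Smoothing the junction, we obtain a rotationally symmetric cap of radius less than $\pi/2$, with $0\le K\le1$, which agrees with the cone near its boundary. Let $r$ be the distance to its center. By Hessian comparison, $(\cos r)''\le-\cos r$ along unit speed geodesics, so geodesic segments in the cap are shorter than $\pi$. Let $g$ be obtained by inserting this cap, scaled by a small $\eta>0$, at each cone point.

Consider a closed geodesic of $g$ which passes through the caps $k$ times. If $k=0$, its length is at least $\sqrt3$ and its index plus nullity is $1$. Suppose that $k\ge1$. Each flat piece develops to a segment between $O(\eta)$-neighborhoods of distinct lattice points. So the length is at least $k(1-O(\eta))$, and at least $\sqrt3-O(\eta)$ if $k=1$. Each half of a passage is shorter than $\pi\eta/2$, and $K\le\eta^{-2}$ on it. By Wirtinger's inequality, the index form is positive definite on the normal fields vanishing at the midpoints of the passages. So the index plus nullity is at most $k$.

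Thus, for small $\eta$, every closed geodesic of length at most $5/2$ is longer than $3/2$ and has index plus nullity at most $2$. Also $2\pi\area(g)<(5/2)^2$, since $\sqrt3\pi<(5/2)^2$. These properties are stable under smooth perturbations of $g$, by compactness and the upper semicontinuity of index plus nullity. Let $\overline K>0$ be the mean of $K$ and solve $\Delta_g\varphi=K-\overline K$. The metric $e^{2t\varphi}g$ has curvature $e^{-2t\varphi}((1-t)K+t\overline K)>0$ for small $t>0$. Comparing volumes, its Gromov width is at most $\sqrt{2\pi\area}<5/2$.
\end{proof}

\section{Convex bodies with quaternionic symmetry}
We use the correspondence between convex bodies and Finsler metrics of Chaidez and Tanny \cite{CT}, which we recall in the course of the proof.

\begin{proof}[Proof of Corollary \ref{cor:Q}]
Both capacities are continuous on convex bodies, so we can assume that $\partial X$ is smooth and strictly convex. Then $c_{HZ}(X)$ is the least action of a closed characteristic on $\partial X$, see \cite{HZ}. Since $c_{Gr}\le c_{HZ}$, it is enough by scaling to show that $c_{HZ}(X)>4\pi$ implies $c_{Gr}(X)\ge4\pi$.

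It follows from \cite[\S 3.2]{FR} and homogeneity that
\[\Pi:\HH\setminus\{0\}\to T^*S^2\setminus S^2,\qquad\Pi(u)=\left(\frac{uj\overline u}{|u|^2},\frac{uk\overline u}4\right),\]
is a double covering which pulls $\lambda_{can}$ back to the radial primitive of $\omega_0$. Right multiplication by $i$ covers the lift of the antipodal map, and right multiplication by $j$ covers $p\mapsto-p$. So $\Pi$ induces the universal covering of $T^*\R P^2\setminus\R P^2$, which has degree $4$. The preimage of $D^*_{g_0}\R P^2$ is $B(4\pi)\setminus\{0\}$.

The preimages of the cotangent fibers under $\Pi$ are the punctured planes $u(\R+j\R)$. On each of them $\Pi$ is the squaring map of $\C$, up to linear identifications. A centrally symmetric convex set in $\C$ is an intersection of symmetric strips, and the square of such a strip is the convex region bounded by a parabola. Hence each fiber of $\Pi(\partial X)$ is a smooth, centrally symmetric curve of positive curvature. So $X\setminus\{0\}$ is the preimage of $D^*_F\R P^2$ for a Finsler metric $F$.

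The fourth iterate of a closed geodesic of $F$ lifts to a closed characteristic on $\partial X$. So $4\sys(F)\ge c_{HZ}(X)>4\pi$, and Theorem \ref{thm:main}(c) gives an embedding of the complement of the zero section in $D^*_{g_0}\R P^2$ into the complement of the zero section in $D^*_F\R P^2$. Its image contains a punctured neighborhood of the zero section. Thus it is surjective, and hence bijective, on the fundamental groups, which have order $4$. It therefore lifts to a symplectic embedding $B(4\pi)\setminus\{0\}\to X$. For $a<4\pi$, a Hamiltonian diffeomorphism supported in $\inte B(4\pi)$ moves the origin out of $B(a)$, and its inverse embeds $B(a)$ into $B(4\pi)\setminus\{0\}$. Hence $c_{Gr}(X)\ge4\pi$.
\end{proof}

\end{document}
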